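\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\W}{{\cal W}}
\newcommand{\cE}{{\cal E}}
\newcommand{\one}{{\bf 1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ii}{{\rm i}}
\DeclareMathOperator{\sgn}{sgn}

\title{Riesz transform and heat kernel regularity\\ at the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider an arbitrary complete non-compact Riemannian manifold and a fixed exponent $p\in(2,\infty)$. We show that the Riesz transform is bounded on $L^p$ if and only if the gradient of the heat semigroup satisfies the natural $L^p$ estimate and the Hodge projector is bounded on $L^p$. The main point is that the gradient estimate alone makes $\|\nabla f\|_s$ and $\|\Delta^{1/2}f\|_s$ equivalent for $p'-\ep<s<p$, hence at the conjugate exponent and beyond. No volume growth condition, Poincar\'e inequality or pointwise heat kernel bound is assumed, and the constants do not depend on the dimension.

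\medskip\noindent{\bf MSC numbers 2020:} 58J35, 42B20
\end{abstract}

\tableofcontents

\section{Introduction}

Auscher, Coulhon, Duong and Hofmann \cite{ACDH} characterized the $L^p$ boundedness of the Riesz transform by an estimate on the gradient of the heat semigroup. Their criterion applies to doubling manifolds with Poincar\'e inequalities, and to open intervals of exponents. Our purpose is to give a criterion which applies to every complete manifold and to one exponent at a time. For this we determine what the gradient estimate yields at both ends of the interval.

\subsection{Background}

Throughout, $M$ is a complete, connected, non-compact Riemannian manifold, with measure $\mu$, gradient $\nabla$ and non-negative Laplace--Beltrami operator $\Delta$. We write $\|\cdot\|_p$ for the $L^p$ norm of a function or a vector field, $\langle\cdot,\cdot\rangle$ for the $L^2$ product, and $p'$ for the exponent conjugate to $p$. The question is for which $p$ one has
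\begin{equation}\label{comparison}
c\|\Delta^{1/2}f\|_p\le\|\nabla f\|_p\le C\|\Delta^{1/2}f\|_p,\qquad f\in C_0^\infty(M).
\end{equation}
The left-hand inequality is called the reverse inequality.

The Riesz transform $R=\nabla\Delta^{-1/2}$ is defined on $L^2$ by the polar decomposition $\nabla=R\Delta^{1/2}$. Thus $R^*\nabla f=\Delta^{1/2}f$. The Hodge projector $\Pi=RR^*$ is the orthogonal projection of $L^2$ vector fields onto the closure of $\nabla C_0^\infty(M)$. We say that $(R_p)$ holds if $R$ is bounded for the $L^p$ norm, and that $(\Pi_p)$ holds if $\Pi$ is. Because the heat semigroup is analytic on $L^p$ (\cite{St}), $(R_p)$ implies
$$
\|\nabla e^{-t\Delta}\|_{p\to p}\le\frac{C}{\sqrt t},\qquad t>0.\eqno(G_p)
$$

\subsection{Main results}

The range $p<2$ was recently settled by Chen, Jiang, Li and Li.

\begin{theo}[\cite{CJLL}, Corollary 1.2]\label{small}
On every complete Riemannian manifold, $(R_p)$ holds for $1<p\le2$, with a constant depending only on $p$.
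\end{theo}

Theorem 1.2 of \cite{ACDH} assumes the volume doubling property $(D)$ and the scaled $L^2$ Poincar\'e inequalities $(P)$. It states that $(G_{p_0})$ then implies $(R_p)$ for $2<p<p_0$, and therefore \eqref{comparison} for $p_0'<p<p_0$. Here is our main result.

\begin{theo}\label{main}
Let $M$ be a complete non-compact Riemannian manifold satisfying $(G_{p_0})$ for some $p_0\in(2,\infty)$. There exists $p_1\in(p_0,\infty)$ such that, with $q_0=p_0'$ and $q_1=p_1'<q_0$, the following assertions hold.
\begin{enumerate}
\item $(R_p)$ holds for $2<p<p_0$.
\item For $q_1<q<\infty$ and every vector field $F\in L^2$,
\begin{equation}\label{reverse}
\|R^*F\|_q\le C\|\Pi F\|_q .
\end{equation}
\item For $p_0\le p<p_1$, $(R_p)$ is equivalent to $(\Pi_p)$.
\end{enumerate}
In particular \eqref{comparison} holds for $q_1<p<p_0$. The exponent $p_1$ and the constants in 1 and 2 depend only on the exponents involved and on the constant in $(G_{p_0})$.
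\end{theo}

The resulting criterion loses nothing in the exponent.

\begin{theo}\label{nsc}
Let $M$ be a complete non-compact Riemannian manifold and let $p\in(2,\infty)$. The following assertions are equivalent:
\begin{enumerate}
\item The Riesz transform is bounded on $L^p$.
\item $(G_p)$ holds and the Hodge projector is bounded on $L^p$.
\end{enumerate}
\end{theo}

For open intervals, assertion 1 of Theorem \ref{main} removes $(D)$ and $(P)$ from \cite{ACDH}, Theorem 1.3.

\begin{cor}\label{open}
Let $M$ be a complete non-compact Riemannian manifold and let $p_0\in(2,\infty]$. Then $(R_p)$ holds for all $p\in(2,p_0)$ if and only if $(G_p)$ does.
\end{cor}

Since $(G_2)$ is always true, interpolation shows that $(G_\infty)$ implies \eqref{comparison} for all $p\in(1,\infty)$. There is also a local statement.

\begin{theo}\label{local}
Let $M$ be a complete non-compact Riemannian manifold on which the inequality $(G_{p_0})$ holds for $0<t\le1$, where $p_0\in(2,\infty)$. There exists $q_1\in(1,p_0')$ such that the norms $\|\nabla f\|_p+\|f\|_p$ and $\|\Delta^{1/2}f\|_p+\|f\|_p$ are equivalent on $C_0^\infty(M)$ for $q_1<p<p_0$.
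\end{theo}

\subsection{Anterior results}

The work closest to ours is of three kinds.

\begin{itemize}
\item[I.] {\em Doubling manifolds.} Following \cite{ACDH}, \cite{AC} and \cite{BF}, Coulhon, Jiang, Koskela and Sikora proved that $(G_p)$ and $(R_p)$ are equivalent for each $p>2$ under $(D)$ and $(P)$ (\cite{CJKS}). In that class $(G_p)$ itself improves to $(G_{p+\ep})$, so the endpoint is reduced to an interior point. Jiang \cite{J} obtained the equivalence for $p$ below the dimension at infinity, under $(D)$, a Gaussian upper bound and Poincar\'e inequalities on the ends.

\item[II.] {\em Manifolds without volume assumption.} Besides Theorem \ref{small}, Chen, Duong, Li and Yan \cite{CDLY} proved $(R_p)$ for all $p>2$ when $|\nabla e^{-t\Delta}f|^2\le Ce^{-t\Delta}(|\nabla f|^2)$. This condition implies $(G_\infty)$ (see the proof of their Lemma 2.1), so their theorem is covered by Corollary \ref{open}.

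\item[III.] {\em The reverse inequality.} Auscher and Coulhon \cite{AC} derived it from $(D)$ and $L^q$ Poincar\'e inequalities. For manifolds with ends, see \cite{DR} and \cite{He}. Auscher and Coulhon also observed (\cite{AC}, Lemma 0.1) that $(R_p)$ follows from $(\Pi_p)$ and the reverse inequality in $L^{p'}$. As pointed out in \cite{HS}, this argument needs the reverse inequality for more than test functions, which is why we prove it in the form \eqref{reverse}.
\end{itemize}

\subsection{About our assumptions}

One would like to have $(R_{p_0})$ in Theorem \ref{main}. The standard example rules this out, as we check in Section \ref{hodge}.

\begin{pro}\label{example}
On the connected sum of two copies of $\mathbb R^n$, $n\ge3$, $(G_n)$ holds and $(R_n)$ fails.
\end{pro}

So the upper end of the range in \eqref{comparison} is optimal, and $(\Pi_p)$ cannot be dropped from Theorem \ref{nsc}. Moreover $(G_{n+\ep})$ fails on this manifold, by Theorem \ref{main}. Hence \eqref{reverse} for $q\le q_0$ can be deduced neither from the direct inequality by duality, nor from a self-improvement of the hypothesis.

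\subsection{About our method}

We never use balls. In place of the Calder\'on--Zygmund decomposition we use an obstacle problem for $\Delta^{1/2}$, an idea due to Ouyang, Spector and Stockdale \cite{OSS} and brought to manifolds in \cite{CJLL}. We need a two-sided version, $f=v+w$, in which $|\Delta^{1/2}v|\le1$ and $\Delta^{1/2}v=\sgn w$ where $w\ne0$. The function $|w|$ serves as a length scale, and the layers $\{|w|\approx2^j\}$ replace Whitney balls. Where \cite{ACDH} subtracts an average and invokes $(P)$, we compose with a periodic function, which makes a function bounded and keeps the size of its gradient.

In Section \ref{below} we show that $\nabla v$ and $\nabla w$ are rarely large at the same place. Iterating the decomposition then gives assertion 1, through a gain from $p>2$ in the spirit of the Christ--Kiselev lemma \cite{CK}.

Section \ref{critical} treats the endpoint. If $\nabla f$ were very small in $L^{q_0}$, then $(G_{p_0})$ would produce a regularization of $w$ with the sign of $w$ and with gradient close to $-\nabla v$. This is incompatible with the obstacle problem, and a weak type estimate at $q_0$ follows. We go beyond $q_0$ by averaging over many levels, a device borrowed from Keith and Zhong \cite{KZ}.

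\section{An obstacle decomposition and resolvent estimates}\label{tools}

Nothing is assumed on $M$ in this section besides completeness. Functions are real valued unless otherwise stated, and pointwise assertions hold almost everywhere. Let $W^{1,2}$ be the domain of $\Delta^{1/2}$ and $\W=W^{1,2}\cap L^\infty$. We use freely the chain and product rules, and the fact that $\nabla u=0$ on each level set of $u$. Set $T_a(t)=\max(-a,\min(t,a))$.

For $\kappa\ge0$ let $A=(\Delta+\kappa^2)^{1/2}$, so that
$$\langle Au,A\psi\rangle=\langle\nabla u,\nabla\psi\rangle+\kappa^2\langle u,\psi\rangle,\qquad u,\psi\in W^{1,2}.$$
By subordination, $Q_y=e^{-yA}$ preserves positivity and contracts every $L^p$.

\subsection{The decomposition}

We start with a form of Kato's inequality.

\begin{lem}\label{kato}
Let $\psi\in W^{1,2}$ and assume that $Z=\{\psi\ne0\}$ has finite measure. Then $\int_{M\setminus Z}|A\psi|\le\int_Z(\sgn\psi)A\psi$. In particular,
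\begin{equation}\label{L1}
\|A\psi\|_1\le2\int_Z|A\psi|\le2\mu(Z)^{1/2}\|A\psi\|_2 .
\end{equation}
\end{lem}

\noindent{\bf Proof:} Since $\psi\in L^1$ and $\int Q_y|\psi|\le\int|\psi|$,
$$\int_{M\setminus Z}|\psi-Q_y\psi|\le\int_{M\setminus Z}Q_y|\psi|\le\int_Z(|\psi|-Q_y|\psi|)\le\int_Z(\sgn\psi)(\psi-Q_y\psi).$$
Divide by $y$, let $y\to0$ and use Fatou's lemma.

\bigskip

A {\em decomposition of $u\in\W$ at level $\lambda>0$} is a splitting $u=v+w$, with $v,w\in\W$, such that
$$|Av|\le\lambda\ \text{ on }M,\qquad Av=\lambda\sgn w\ \text{ on }\Omega=\{w\ne0\}.$$

\begin{lem}\label{obstacle}
Every $u\in\W$ has a decomposition at every level. Any such decomposition satisfies
\begin{equation}\label{energy}
\lambda^2\mu(\Omega)\le\|Av\|_2^2,\qquad\|Av\|_2^2+\|Aw\|_2^2\le\|Au\|_2^2,
\end{equation}
and, for all $\psi\in W^{1,2}$ with $\mu\{\psi\ne0\}<\infty$,
\begin{equation}\label{sign}
\langle Av,A\psi\rangle\ge-2\lambda\,\mu\{\psi\ne0,\ \psi w\le0\}^{1/2}\,\|A\psi\|_2 .
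\end{equation}
\end{lem}

\noindent{\bf Proof:} Minimize $\frac12\|A^{1/2}(u-w)\|_2^2+\lambda\|w\|_1$ over $w\in{\cal D}(A^{1/2})\cap L^1$. Truncating $u-w$ at height $\|u\|_\infty$ increases neither term. So there is a minimizing sequence bounded in $L^1\cap L^\infty$, hence in ${\cal D}(A^{1/2})$. By convexity there is a bounded minimizer $w$. Put $v=u-w$.

Consider the non-negative form $B_y(a,b)=y^{-1}\langle A^{1/2}a,(I-Q_y)A^{1/2}b\rangle$. The competitors $(1-t)w+tQ_yw$, $0<t<1$, have $L^1$ norm at most $\|w\|_1$, so $B_y(v,w)\ge0$. By Cauchy--Schwarz, $B_y(w,w)\le B_y(u,u)\le\|Au\|_2^2$. Letting $y\to0$ gives $w\in W^{1,2}$. The competitors $w+t\psi$, $\psi\in C_0^\infty$, now give $|Av|\le\lambda$, and the competitors $(1+t)w$ give $\langle Av,w\rangle=\lambda\|w\|_1$. Thus $Av=\lambda\sgn w$ on $\Omega$.

For any decomposition, Lemma \ref{kato} yields
$$\langle Av,A\psi\rangle\ge\int_{\{\psi\ne0\}}(Av-\lambda\sgn\psi)A\psi .$$
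The integrand vanishes where $\psi w>0$, whence \eqref{sign}. The first part of \eqref{energy} is clear. The second follows from \eqref{sign} with $\psi=w$.

\bigskip

We fix some notation for the layers. Set
$$V_j=\{2^{j-4}<|w|<2^{j+4}\},\qquad j\in\mathbb Z,$$
so that $\sum_j\one_{V_j}\le8\cdot\one_\Omega$. Let $\phi$ be a smooth odd function, non-negative on $(0,\infty)$ and supported in $\{1/2\le|t|\le2\}$, such that the functions $\phi_j(t)=2^j\phi(2^{-j}t)$ satisfy $\sum_j\phi_j(t)=t$. Let $\theta$ be smooth and even, with $0\le\theta\le1$, equal to $1$ on $\{1/4\le|t|\le4\}$ and supported in $\{1/8<|t|<8\}$. Put $\theta_j=\theta(2^{-j}w)$.

\subsection{Resolvents}

For $k\in\mathbb Z$ let $J_k=(I+4^k\Delta)^{-1}=\int_0^\infty e^{-t}e^{-4^kt\Delta}\,dt$. If $G\in W^{1,2}$ and $z=G-J_kG$, then
\begin{equation}\label{weak}
\langle\nabla z,\nabla\psi\rangle+4^{-k}\langle z,\psi\rangle=\langle\nabla G,\nabla\psi\rangle,\qquad\psi\in W^{1,2}.
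\end{equation}
It follows that $\|\nabla z\|_2\le\|\nabla G\|_2$ and
\begin{equation}\label{Ek}
\cE_k(G):=\|\nabla J_kG\|_2^2+4^{-k}\|G-J_kG\|_2^2=\langle\nabla G,\nabla J_kG\rangle\le\|\nabla G\|_2^2 .
\end{equation}

\begin{lem}\label{res}
Let $G\in\W$ and $2\le r<\infty$. Then $\|G-J_kG\|_r\le C_r2^k\|\nabla G\|_r$. If $\kappa>0$, then for all $u\in W^{1,2}$,
$$\kappa\|u\|_\infty\le\|Au\|_\infty,\qquad\|u-J_ku\|_\infty\le2^{k+1}\|Au\|_\infty .$$
\end{lem}

\noindent{\bf Proof:} Taking $\psi=|z|^{r-2}z$ in \eqref{weak} gives $4^{-k}\|z\|_r^r\le\frac{r-1}4\int|z|^{r-2}|\nabla G|^2$, and H\"older's inequality proves the first claim.

Next, $A^{-1}=\int_0^\infty a(s)e^{-s\Delta}ds$, where $a(s)=(\pi s)^{-1/2}e^{-\kappa^2s}$ has integral $1/\kappa$. As $a$ is decreasing, the norm of $(I-e^{-t\Delta})A^{-1}$ on $L^\infty$ is at most $2\int_0^ta\le4\sqrt{t/\pi}$. Averaging in $t$ gives the last inequality.

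\bigskip

The next lemma says that $\nabla J_kG$ is close to $\nabla G$ in measure wherever $\Delta G$ is controlled in $L^1$. The truncation argument is familiar from equations with measure data (see \cite{BM}).

\begin{lem}\label{smooth}
Let $G\in W^{1,2}$, $\zeta\in W^{1,2}_{loc}$ with $0\le\zeta\le1$, $j\in\mathbb Z$ and $E\ge0$. Assume that $\|\nabla G\|_2^2+4^j\|\nabla\zeta\|_2^2\le E$ and that
$$|\langle\nabla G,\nabla(\zeta\psi)\rangle|\le2^{-j}E\|\psi\|_\infty\qquad\text{for all }\psi\in\W .$$
Then, for every integer $m\ge0$,
$$\mu\{\zeta=1,\ |\nabla G-\nabla J_{j-m}G|>2^{-m/8}\}\le3\cdot2^{-m/2}E .$$
\end{lem}

\noindent{\bf Proof:} Let $z=G-J_{j-m}G$ and $a=2^{j-3m/4}$. By \eqref{Ek}, $\mu\{|z|>a\}\le a^{-2}4^{j-m}E=2^{-m/2}E$. Testing \eqref{weak} with $\zeta T_a(z)$ gives
$$\int_{\{|z|\le a\}}\zeta|\nabla z|^2\le a2^{-j}E+a\|\nabla\zeta\|_2\|\nabla z\|_2\le2\cdot2^{-3m/4}E .$$
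Conclude by Chebyshev's inequality.

\section{The Riesz transform below the critical exponent}\label{below}

In this section and the next we assume $(G_{p_0})$. We use it only through its consequence
\begin{equation}\label{GJ}
2^k\|\nabla J_kh\|_{p_0}\le C\|h\|_{p_0},\qquad k\in\mathbb Z.
\end{equation}
Here $\kappa>0$, and constants are independent of $\kappa$ unless we say otherwise. Consider the property that, for all $\kappa>0$ and $u\in\W$ with $Au$ bounded,
$$\|\nabla u\|_r^r\le C\|Au\|_\infty^{r-2}\|Au\|_2^2 .\eqno(A_r)$$
It holds for $r=2$. We fix $r\in[2,p_0)$, assume $(A_r)$, and set
$$\alpha=\frac18\Big(\frac1r-\frac1{p_0}\Big).$$
We shall prove $(A_\rho)$ for $r<\rho<r+\alpha$.

\subsection{Thick and thin sets}

Fix $L\ge2$. A set $D$ of finite measure is {\em $k$-thick} if there exists $\chi\in W^{1,2}$ with $0\le\chi\le1$, $\chi=1$ on $D$, and
\begin{equation}\label{thick}
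\mu\{\chi>0\}+4^k\|\nabla\chi\|_2^2\le L\,\mu(D).
\end{equation}
It is {\em $k$-thin} if all its $k$-thick subsets are null. A $k$-thin set is $l$-thin for all $l\ge k$.

Inside a set $S$ of finite measure, a countable disjoint union of $k$-thick sets is $k$-thick: take the supremum of the functions $\chi$. By choosing a maximal disjoint family of non-null $k$-thick subsets, we can therefore split $S$ into a $k$-thick set and a $k$-thin set.

\begin{lem}\label{thin}
If $D$ is $k$-thin and $G\in\W$, then
$$\int_D|\nabla J_kG|\le CL^{-\alpha}\mu(D)^{1/r'}\sum_{l\ge k}\min\big(\|\nabla G\|_r,\,2^{-l}\|G\|_r\big).$$
\end{lem}

\noindent{\bf Proof:} By the resolvent identity, $\nabla J_kG=\frac34\sum_{l\ge k}\nabla J_l(G-J_{l+1}G)$ in $L^2$. In view of Lemma \ref{res}, it suffices to show that, for $l\ge k$ and $h\in L^2\cap L^r$,
$$\int_D2^l|\nabla J_lh|\le CL^{-\alpha}\mu(D)^{1/r'}\|h\|_r .$$
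We may assume $\|h\|_r^r=\mu(D)$. Write $h=h_1+h_2$, where $h_1=h\one_{\{|h|\le b\}}$ and $b^r=L^{-1/8}$. Since $\|h_1\|_{p_0}^{p_0}\le b^{p_0-r}\mu(D)$, \eqref{GJ} and H\"older's inequality bound the contribution of $h_1$ by $CL^{-\alpha}\mu(D)$.

Both $\|h_2\|_1$ and $\|h_2\|_2^2$ are at most $L^{1/8}\mu(D)$. Let $z=J_lh_2$, $a=L^{-1/4}$ and $D'=D\cap\{|z|>a\}$. Testing the equation $z+4^l\Delta z=h_2$ with $T_a(z)$ and with $z$ gives
$$4^l\int_{\{|z|\le a\}}|\nabla z|^2\le L^{-1/8}\mu(D),\qquad\|z\|_2^2+4^l\|\nabla z\|_2^2\le L^{1/8}\mu(D).$$
The function $\chi=\min(1,(2|z|/a-1)_+)$ equals $1$ on $D'$, and
$$\mu\{\chi>0\}+4^l\|\nabla\chi\|_2^2\le4L^{5/8}\mu(D).$$
As $D$ is $l$-thin, this forces $\mu(D')\le4L^{-3/8}\mu(D)$. Cauchy--Schwarz on $D\setminus D'$ and on $D'$ now gives
$$\int_D2^l|\nabla z|\le(L^{-1/16}+2L^{-1/8})\mu(D).$$
Since $\alpha\le1/16$, the lemma is proved.

\subsection{The two gradients are rarely large together}

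\begin{pro}\label{disjoint}
Let $u\in\W$ satisfy $|Au|\le1$, and let $u=v+w$ be a decomposition at a level $\lambda\le1$. Then, for $r<\rho<r+\alpha$,
$$\big\|\min(|\nabla v|,|\nabla w|)\big\|_\rho^\rho\le C\lambda^{-2}\|Au\|_2^2 .$$
\end{pro}

\noindent{\bf Proof:} Put $E=\lambda^{-2}\|Au\|_2^2$ and $S=\{|\nabla v|>L,\ |\nabla w|>L\}\subset\Omega$. Since $\|\nabla v\|_2^2\le E$, it is enough to prove that
\begin{equation}\label{goal}
\mu(S)\le CL^{-r-\alpha}E
\end{equation}
for $L$ larger than a constant. Thickness refers to this value of $L$. Let $n$ be the least integer with $2^{-n/2}\le L^{-r-1}$.

We have $|Av|\le1$ and $|Aw|\le2$, hence $\kappa|v|\le1$ and $\kappa|w|\le2$. Set $H=1+|\nabla v|+|\nabla w|$ and $E_j=\int_{V_j}H^r$. By $(A_r)$ and \eqref{energy}, $\sum_jE_j\le CE$.

Call a sequence $(G_j)$ in $\W$ {\em adapted} if $2^{-j}|G_j|+|\nabla G_j|\le CH\one_{V_j}$. Let $m\in\mathbb Z$, and let $X_j$ be disjoint subsets of $S$ such that $X_j$ is $(j-m)$-thin. For an adapted sequence, Lemma \ref{thin} and H\"older's inequality give
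\begin{equation}\label{adapted}
\sum_j\int_{X_j}|\nabla J_{j-m}G_j|\le C\gamma_mL^{-\alpha}\mu(S)^{1/r'}E^{1/r},
\end{equation}
where $\gamma_m=\sum_{l\ge0}\min(1,2^{m-l})$. Note that $\sum_{m\le n+1}\gamma_m\le Cn^2$. We abbreviate
$$\Theta=n^2L^{-1-\alpha}\mu(S)^{1/r'}E^{1/r}+2^{-n/2}E .$$

\medskip\noindent{\em Step 1: cutting $S$.}
Define $k_0$ by $2^{k_0}\le1/\kappa<2^{k_0+1}$. For $k=k_0,k_0-1,\ldots$ in turn, remove a $k$-thick set $S_k$ from what is left of $S$, so that the remainder $S^k=S\setminus\bigcup_{k\le i\le k_0}S_i$ is $k$-thin.

The sets $U_j=\{2^j\le|w|<2^{j+1}\}$, $j\le k_0+1$, cover $S$. A point of $S\cap U_j$ lies either in $S^{j-n}$ or in some $S_i$ with $i\ge j-n$. Therefore
\begin{equation}\label{cut}
S=\bigcup_{j\le k_0+1}(U_j\cap S^{j-n})\ \cup\ S_{k_0}\ \cup\bigcup_{k\le k_0}D_k,
\end{equation}
where $D_k=S_{k-1}\cap\{|w|<2^{k+n}\}$. The sets $D_k$ are disjoint, and $D_k\subset S^k$ is $k$-thin. On the first union we use that $\nabla v$ is large, and on the rest that $\nabla w$ is large.

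\medskip\noindent{\em Step 2: the sets $U_j\cap S^{j-n}$.}
The sequence $G_j=2^j\theta_j\sin(2^{-j}v)$ is adapted. Let $\zeta$ be smooth and even, with $0\le\zeta\le1$, equal to $1$ on $\{1\le|t|\le2\}$ and supported in $\{1/2<|t|<4\}$. Put $\zeta_j=\zeta(2^{-j}w)$. We check that Lemma \ref{smooth} applies to $G_j$ and $\zeta_j$, with $CE_j$ in place of $E$.

Take $\psi\in\W$ with $|\psi|\le1$, and set $\xi=\zeta_j\psi\cos(2^{-j}v)$. Since $\theta_j=1$ where $\zeta_j\ne0$,
$$\langle\nabla G_j,\nabla(\zeta_j\psi)\rangle=\langle\nabla v,\nabla\xi\rangle+2^{-j}\int\zeta_j\psi\sin(2^{-j}v)|\nabla v|^2 .$$
The last term is at most $2^{-j}E_j$ in absolute value. Let $\sigma=\zeta_j\sgn w\in\W$. The functions $\sigma\pm\xi$ have the sign of $w$ wherever they do not vanish, so \eqref{sign} gives $|\langle Av,A\xi\rangle|\le\langle Av,A\sigma\rangle$. Using $\kappa|v|\le1$ and $\kappa\le2^{1-j}$, we obtain
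$$|\langle\nabla v,\nabla\xi\rangle|\le|\langle\nabla v,\nabla\sigma\rangle|+2\kappa^2\int|v|\zeta_j\le C2^{-j}E_j,$$
as required.

Thus $|\nabla G_j|\le1+|\nabla J_{j-n}G_j|$ on $U_j$, outside a set of measure at most $C2^{-n/2}E_j$. The same holds if the sine is replaced by the cosine in the definition of $G_j$. At each point of $U_j\cap S$, one of the two functions has gradient larger than $L/2$. By \eqref{adapted} with $m=n$ and Chebyshev's inequality,
$$\sum_j\mu(U_j\cap S^{j-n})\le C\Theta .$$

\medskip\noindent{\em Step 3: high frequencies of $w$.}
Let $z_{k_0}=w$, and $z_i=w-J_{i+1}w$ for $i<k_0$. Then $|Az_i|\le4$, and $|z_i|\le2^{i+3}$ by Lemma \ref{res}. Let $\chi$ be associated with $S_i$ as in \eqref{thick}. Put $\psi=\chi^2z_i$, $X=\|\chi\nabla z_i\|_2$ and $Y=(L\mu(S_i))^{1/2}$. As $\kappa2^i\le1$, we have $\|A\psi\|_2\le X+CY$. By \eqref{L1},
$$X^2-CXY\le\langle\nabla z_i,\nabla\psi\rangle\le\langle Az_i,A\psi\rangle\le8Y(X+CY).$$
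Hence $\int_{S_i}|\nabla z_i|^2\le CL\mu(S_i)$, and
$$\sum_i\mu\big(S_i\cap\{|\nabla z_i|>L/2\}\big)\le CL^{-1}\mu(S).$$
This accounts for $S_{k_0}$, and for the points of $D_k$ where $|\nabla J_kw|\le L/2$.

\medskip\noindent{\em Step 4: low frequencies of $w$.}
The sequence $w_j=\phi_j(w)$ is adapted, and its sum is $w$ in $L^2$. So $|\nabla J_kw|\le\sum_m|\nabla J_kw_{k+m}|$. By \eqref{adapted} with $X_j=D_{j-m}$,
$$\sum_k\int_{D_k}\ \sum_{m\le n+1}|\nabla J_kw_{k+m}|\le CL\Theta .$$

For $m\ge n+2$ and $j=k+m$, apply Lemma \ref{smooth} to $G=w_j$. Take for $\zeta$ a smooth function of $2^{-j}w$, equal to $1$ where $|w|\le2^{j-2}$ and to $0$ where $|w|\ge2^{j-1}$. Then $\langle\nabla w_j,\nabla(\zeta\psi)\rangle=0$ for all $\psi\in\W$. On $D_k$ we have $\zeta=1$ and $\nabla w_j=0$, so
$$\mu\big(D_k\cap\{|\nabla J_kw_{k+m}|>2^{-m/8}\}\big)\le C2^{-m/2}E_{k+m}.$$
The sum of these measures over $k$ and $m\ge n+2$ is at most $C2^{-n/2}E$. Outside these sets, the terms with $m\ge n+2$ add up to less than $13$. For $L\ge52$ we conclude that
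$$\sum_k\mu\big(D_k\cap\{|\nabla J_kw|>L/2\}\big)\le C\Theta .$$

\medskip
By \eqref{cut}, the last three steps give $\mu(S)\le CL^{-1}\mu(S)+C\Theta$. For large $L$, Young's inequality yields
$$\mu(S)\le C\big(n^{2r}L^{-r-r\alpha}+L^{-r-1}\big)E.$$
Since $n\le C\log L$ and $r\ge2$, this proves \eqref{goal}.

\subsection{Proof of the first assertion of Theorem \ref{main}}

Let $r<\rho<r+\alpha$, $s=\rho'$ and $T=\nabla A^{-1}$. Fix a compact set $\Sigma\subset M$. Let $K$ be the best constant such that
$$\mu\{|T^*F|>t\}\le(K\|F\|_s/t)^s$$
for all $t>0$ and all bounded vector fields $F$ vanishing outside $\Sigma$. We shall bound $K$ independently of $\Sigma$ and $\kappa$.

\medskip\noindent{\em Step 1: $K$ is finite.}
View a relatively compact neighbourhood $O$ of $\Sigma$ as an open subset of a closed Riemannian manifold, with Laplacian $\tilde\Delta$. For $h\in L^2\cap L^\rho$, the function $e^{-t\Delta}h-e^{-t\tilde\Delta}(\one_Oh)$ solves the heat equation in $O$ with zero initial data, and its $L^\rho(O)$ norm is at most $2\|h\|_\rho$. By interior regularity, its gradient is bounded on $\Sigma\times(0,\infty)$ by $C_\Sigma\|h\|_\rho$. Integrate against $e^{-\kappa^2t}t^{-1/2}dt$, and recall that $\nabla(\tilde\Delta+\kappa^2)^{-1/2}$ is a pseudodifferential operator of order $0$. It follows that $T$ is bounded from $L^\rho(M)$ to $L^\rho(\Sigma)$, with a norm depending on $\Sigma$ and $\kappa$. So $K<\infty$, and we may assume $K>0$.

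We record the dual form of the definition of $K$:
\begin{equation}\label{dual}
\int_\Sigma|\nabla u|^\rho\le C_\rho K^\rho\|Au\|_\infty^{\rho-2}\|Au\|_2^2 .
\end{equation}
To see this, take $\|F\|_s=1$ and split $T^*F$ at height $t$, which gives
$$|\langle F,\nabla u\rangle|=|\langle T^*F,Au\rangle|\le C_\rho K^st^{1-s}\|Au\|_\infty+C_\rho(K^st^{2-s})^{1/2}\|Au\|_2 .$$
Then choose $t$ so that $(K/t)^s=\|Au\|_2^2/\|Au\|_\infty^2$.

\medskip\noindent{\em Step 2: iterating the decomposition.}
By homogeneity we can choose $F$ such that $g=T^*F$ satisfies
$$E:=\mu\{|g|>1\}\ge\tfrac12(K\|F\|_s)^s>0.$$
Then $\mu\{|g|>t\}\le2Et^{-s}$ for all $t$. Let $g_\Lambda=g\one_{\{|g|\le\Lambda\}}$. For every set $Z$,
\begin{equation}\label{tails}
\int_Z|g|\le C_\rho E^{1/s}\mu(Z)^{1/\rho},\quad\|g-g_\Lambda\|_1\le C_\rho\Lambda^{1-s}E,\quad\|g_\Lambda\|_2^2\le C_\rho\Lambda^{2-s}E .
\end{equation}

We shall choose $\ep\in(0,1)$, then an integer $m$, then $\Lambda\ge4$, all depending only on $\rho$. Let $w_0=A^{-1}g_\Lambda\in\W$. For $k=1,\ldots,m$, let $w_{k-1}=v_k+w_k$ be a decomposition at level $\ep$, and $\Omega_k=\{w_k\ne0\}$. Set
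$$h_k=\sum_{i\le k}Av_i=g_\Lambda-Aw_k,\qquad X_k=\|h_k\|_2^2+\sum_{i\le k}\|Av_i\|_2^2 .$$
By \eqref{energy}, $\sum_{i\le k}\|Av_i\|_2^2+\|g_\Lambda-h_k\|_2^2\le\|g_\Lambda\|_2^2$. Since $|h_k|\le m$, this gives
\begin{equation}\label{lower}
\tfrac12X_k\le\langle g_\Lambda,h_k\rangle\le\Big\langle F,\sum_{i\le k}\nabla v_i\Big\rangle+C_\rho m\Lambda^{1-s}E .
\end{equation}

We claim that if $\beta=1/(m\ep^2)$ is small enough in terms of $\rho$, then $X_k\ge E/64$ for some $k\le m$. Suppose not. By \eqref{energy}, there is $k$ with $\mu(\Omega_k)\le\beta E$. By \eqref{L1} and \eqref{tails},
$$\|g_\Lambda-h_k\|_1\le2\int_{\Omega_k}(|g|+|h_k|)\le C_\rho\beta^{1/\rho}E\le E/4 .$$
The set $\{1<|g|\le\Lambda\}$ has measure between $E/2$ and $E$. Integrating $|g_\Lambda|$ over it gives $E/2\le E/4+E^{1/2}\|h_k\|_2\le3E/8$, a contradiction. We fix $k$ as in the claim.

\medskip\noindent{\em Step 3: conclusion.}
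Let $y_i=\min(|\nabla v_i|,|\nabla w_i|)$. Then
\begin{equation}\label{max}
\Big|\sum_{i\le k}\nabla v_i\Big|\le\max_{i\le k}|\nabla v_i|+2\sum_{i\le k}y_i .
\end{equation}
This is clear at a point where $y_i=|\nabla v_i|$ for all $i\le k$. Elsewhere, let $l$ be the first index for which this fails, so that $y_l=|\nabla w_l|$. One always has $|\nabla w_i|\le|\nabla w_{i-1}|+y_i$, hence $|\nabla w_k|\le\sum_{l\le i\le k}y_i$. Now \eqref{max} follows from $\sum_{i\le k}v_i=\sum_{i<l}v_i+v_l+w_l-w_k$.

Proposition \ref{disjoint}, applied to $w_{i-1}/(\Lambda+m)$, shows that $\sum_i\|y_i\|_\rho\le C'E^{1/\rho}$. Here $C'$ depends on $\ep$, $m$ and $\Lambda$, but not on $\Sigma$ or $\kappa$. By \eqref{dual},
$$\int_\Sigma\max_{i\le k}|\nabla v_i|^\rho\le C_\rho K^\rho\ep^{\rho-2}X_k .$$
Insert these bounds in \eqref{lower}, use $\|F\|_s\le(2E)^{1/s}/K$ and $E\le64X_k$, and divide by $X_k$. The result is
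$$1\le C_\rho\big(\ep^{1-2/\rho}+m\Lambda^{1-s}+C'/K\big).$$
Choose $\ep$ so that the first term contributes at most $1/4$. Then choose $m$ as the claim requires, and $\Lambda$ so that the second term contributes at most $1/4$. We obtain $K\le2C_\rho C'$.

Thus $T^*$ is of weak type $(\rho',\rho')$ uniformly in $\kappa$, and \eqref{dual} gives $(A_\rho)$. Starting from $r=2$ and replacing $r$ repeatedly by $r+\alpha/2$, we reach exponents $\rho$ arbitrarily close to $p_0$ in finitely many steps. By Marcinkiewicz interpolation with $L^2$ and duality, $T$ is bounded on $L^p$ for $2<p<p_0$, uniformly in $\kappa$. For $h\in L^2$, $Th\to Rh$ in $L^2$ as $\kappa\to0$. So $(R_p)$ follows from Fatou's lemma.

\section{The reverse inequality at the critical exponent and beyond}\label{critical}

From now on $\kappa=0$, so that $A=\Delta^{1/2}$. For $1<s<2$ and a vector field $F$, set
$$\Phi_s(F)=\int_M\min(|F|^2,|F|^s)\,d\mu .$$

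\subsection{A weak type estimate at the exponent $q_0$}

\begin{pro}\label{endpoint}
If $f=v+w$ is a decomposition of $f\in\W$ at level $\lambda$, then
$$\mu(\Omega)\le\lambda^{-2}\|\nabla v\|_2^2\le C\,\Phi_{q_0}(\nabla f/\lambda).$$
\end{pro}

\noindent{\bf Proof:} We may take $\lambda=1$. Put $E=\|\nabla v\|_2^2$, so that $\mu(\Omega)\le E$. Let $r=1+p_0/2$, and define $\sigma>2$ by $2/r+2/\sigma=1$. Since $|Av|\le1$, Section \ref{below} gives
\begin{equation}\label{vr}
\|\nabla v\|_r^r\le CE .
\end{equation}
Let $\eta=2^{-a}$, where $a\ge4$ is an integer, and suppose that
\begin{equation}\label{absurd}
\Phi_{q_0}(\nabla f)\le\eta^{5q_0}E .
\end{equation}
We shall deduce that $E\le C\eta^{1/\sigma}E$, with $C$ independent of $\eta$. For a fixed small $\eta$, \eqref{absurd} then forces $E=0$, which proves the proposition.

Write $|\nabla f|=b_1+b_2$, where $b_1=|\nabla f|\one_{\{|\nabla f|\le1\}}$. Outside $\Omega$ we have $\nabla v=\nabla f$. Hence, by \eqref{vr} and \eqref{absurd},
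\begin{equation}\label{outside}
\int_{M\setminus\Omega}|\nabla v|^2\le\|b_1\|_2^2+\|\nabla v\|_r^2\,\mu\{|\nabla f|>1\}^{2/\sigma}\le C\eta^{1/\sigma}E .
\end{equation}
It remains to bound the integral over $\Omega$.

\medskip\noindent{\em Step 1: regularizing $w$ and $f$ on each layer.}
Let $\tau$ be smooth, supported in $\{1/16<|t|<16\}$, with $\tau(t)=t$ for $1/8\le|t|\le8$. Set $\delta_j=\eta2^j$ and
$$G_j=2^j\tau(2^{-j}w),\qquad g_j=\delta_j\theta_je^{\ii f/\delta_j},\qquad\hat G_j=J_{j-3a}G_j,\qquad\hat g_j=J_{j-3a}g_j .$$
For the complex function $g_j$, $\cE_k(g_j)$ denotes the sum of the energies of its real and imaginary parts. We have $|G_j|+|g_j|\le C2^j\one_{V_j}$, so by \eqref{GJ}
$$\|\nabla\hat G_j\|_{p_0}+\|\nabla\hat g_j\|_{p_0}\le C\eta^{-3}\mu(V_j)^{1/p_0}.$$
Since $\nabla w=\nabla f-\nabla v$,
$$|\nabla G_j|\le C(b_1+b_2+|\nabla v|)\one_{V_j},\qquad|\nabla g_j|\le C(b_1+b_2+\eta|\nabla v|)\one_{V_j}.$$
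In the identity \eqref{Ek}, pair $b_2$ with the $L^{p_0}$ bound above, and treat the other terms by Cauchy--Schwarz and absorption. This gives
$$\cE_{j-3a}(g_j)\le C\int_{V_j}(b_1^2+\eta^2|\nabla v|^2)+C\eta^{-3}\|b_2\one_{V_j}\|_{q_0}\,\mu(V_j)^{1/p_0}.$$
The same bound holds for $G_j$ without the factor $\eta^2$. Summing over $j$ with H\"older's inequality and \eqref{absurd}, we get
\begin{equation}\label{sums}
\sum_j\cE_{j-3a}(G_j)\le CE,\qquad\sum_j\cE_{j-3a}(g_j)\le C\eta^2E .
\end{equation}
In particular, the sets $Z_j=\{|G_j-\hat G_j|+|g_j-\hat g_j|>\eta\delta_j\}$ satisfy
\begin{equation}\label{Zj}
\sum_j\mu(Z_j)\le C\eta^2E .
\end{equation}

\medskip\noindent{\em Step 2: the test functions.}
The function $\hat G_j$ approximates $w$ on the layer. We correct it by means of $\hat g_j$, so that its gradient becomes close to $-\nabla v$. Let
$$\omega_j=\delta_j^{-1}\hat g_j\,e^{-\ii(v+\hat G_j)/\delta_j},\qquad\tilde w_j=\hat G_j+\delta_j\,{\rm Im}\,\omega_j .$$
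Then $|\omega_j|\le J_{j-3a}\one_{V_j}\le1$, and differentiation gives
\begin{equation}\label{newton}
\nabla\tilde w_j+\nabla v=(1-{\rm Re}\,\omega_j)(\nabla v+\nabla\hat G_j)+{\rm Im}\big(e^{-\ii(v+\hat G_j)/\delta_j}\nabla\hat g_j\big).
\end{equation}
Let $\beta:[0,1]\to[0,1]$ be smooth, equal to $0$ on $[0,1/4]$ and to $1$ on $[1/2,1]$. Define
$$\psi_j=\beta(|\omega_j|)\,\phi_j(\tilde w_j)\in\W,\qquad F_j=\nabla\psi_j+\phi_j'(w)\nabla v .$$
Both vanish outside $Y_j=V_j\cup\{|\omega_j|>1/4\}$, which has finite measure.

We need to control the overlap $N=\sum_j\one_{Y_j}$. For $h\ge0$,
$$\int Nh\le\sum_j\int_{V_j}(h+4J_{j-3a}h)\le8\int_\Omega\big(h+4\sup_kJ_kh\big).$$
By the maximal ergodic theorem (see \cite{St}), $h\mapsto\sup_kJ_k|h|$ is bounded on $L^t$ for $1<t<\infty$, with a constant depending only on $t$. By duality, $\|N\|_t\le C_tE^{1/t}$ for $1<t<\infty$. Let $Z=\bigcup_jZ_j$. H\"older's inequality, \eqref{vr} and \eqref{Zj} give
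\begin{equation}\label{overlap}
\int_MN|\nabla v|^2\le CE,\qquad\int_ZN|\nabla v|^2\le\|N\|_\sigma\|\nabla v\|_r^2\,\mu(Z)^{1/\sigma}\le C\eta^{2/\sigma}E .
\end{equation}

Put $H_j=|\nabla\hat G_j|+\eta^{-1}|\nabla\hat g_j|+|\nabla v|\one_{Y_j}$. By \eqref{newton}, the bound $|\nabla|\omega_j||\le|\nabla\hat g_j|/\delta_j$, \eqref{sums} and \eqref{overlap},
\begin{equation}\label{Hj}
|\nabla\psi_j|+|F_j|\le CH_j,\qquad\sum_j\|H_j\|_2^2\le CE .
\end{equation}

\medskip\noindent{\em Step 3: behaviour outside $Z_j$.}
We claim that, on $M\setminus Z_j$,
\begin{equation}\label{good}
\psi_j\ne0\ \Longrightarrow\ \psi_jw>0,\qquad\text{and}\qquad|F_j|\le C\eta H_j .
\end{equation}
Where $\theta_j=0$, we have $|\omega_j|\le\eta$. So $\psi_j$ and $\phi_j'(w)$ vanish, and so does $F_j$.

Where $\theta_j\ne0$, we have $G_j=w$, hence $|\hat G_j-w|\le\eta\delta_j$ and $|\tilde w_j-w|\le2\delta_j\le2^{j-3}$. If moreover $|w|\notin[2^{j-2},2^{j+2}]$, then $\psi_j$, $\phi_j'(w)$ and $F_j$ vanish again.

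In the remaining case $\theta_j=1$, and $\tilde w_j$ has the sign of $w$. This proves the first part of \eqref{good}. Since $f=v+w$, we also have $|\omega_j-1|\le2\eta$. Therefore $\beta(|\omega_j|)=1$ and
$$F_j=\phi_j'(\tilde w_j)(\nabla\tilde w_j+\nabla v)+\big(\phi_j'(w)-\phi_j'(\tilde w_j)\big)\nabla v .$$
The second part of \eqref{good} follows from \eqref{newton} and $|\phi_j''|\le C2^{-j}$.

\medskip\noindent{\em Step 4: conclusion.}
Since $\sum_j\phi_j'(w)=\one_\Omega$,
$$\int_\Omega|\nabla v|^2=\sum_j\langle\nabla v,F_j\rangle-\sum_j\langle\nabla v,\nabla\psi_j\rangle .$$
Both series converge absolutely, by \eqref{Hj}. By \eqref{overlap}, \eqref{Hj} and \eqref{good},
$$\sum_j|\langle\nabla v,F_j\rangle|\le C\eta E+CE^{1/2}\Big(\int_ZN|\nabla v|^2\Big)^{1/2}\le C\eta^{1/\sigma}E .$$
By \eqref{sign}, \eqref{good}, \eqref{Zj} and \eqref{Hj},
$$-\sum_j\langle\nabla v,\nabla\psi_j\rangle\le2\sum_j\mu(Z_j)^{1/2}\|\nabla\psi_j\|_2\le C\eta E .$$
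Together with \eqref{outside}, this gives $E\le C\eta^{1/\sigma}E$, and the proposition is proved.

\subsection{Self-improvement}

Fix $f\in\W$ with $\nabla f\ne0$. For each $\lambda>0$ choose a decomposition $f=v_\lambda+w_\lambda$ at level $\lambda$. Put $\Omega_\lambda=\{w_\lambda\ne0\}$ and $\nu(\lambda)=\lambda^{-2}\|\nabla v_\lambda\|_2^2$, so that $\mu(\Omega_\lambda)\le\nu(\lambda)$.

\begin{pro}\label{improve}
There exist $q_1\in(1,q_0)$ and $C$, depending only on $p_0$ and on the constant in $(G_{p_0})$, such that $\nu(\lambda)\le C\,\Phi_{q_1}(\nabla f/\lambda)$ for all $\lambda>0$.
\end{pro}

\noindent{\bf Proof:} Write $q=q_0$. We first show that, for every integer $m\ge1$,
\begin{equation}\label{recursion}
\nu(\lambda)\le\frac{C_0}{\lambda^2}\int_{\{|\nabla f|\le4^m\lambda\}}|\nabla f|^2+\frac{C_0}{m^q}\sum_{k=m+1}^{2m}2^{kq}\nu(2^k\lambda),
\end{equation}
with $C_0$ independent of $m$. We may take $\lambda=1$. All sums below are over $m<k\le2m$. Set
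$$\tilde f=\frac1m\sum_kv_{2^k},\qquad Y_k=\Omega_{2^k}\cup\{|\nabla v_{2^k}|>2^k\},\qquad y_k=|\nabla v_{2^k}|\one_{Y_k}.$$
Then $\mu(Y_k)\le2\nu(2^k)$. Outside $Y_k$ we have $\nabla v_{2^k}=\nabla f$ and $|\nabla f|\le4^m$. Therefore
$$|\nabla\tilde f|\le|\nabla f|\one_{\{|\nabla f|\le4^m\}}+\frac1m\sum_ky_k .$$
At a point of $\bigcup_kY_k$, let $l$ be the largest index such that the point lies in $Y_l$. By the inequalities of Cauchy--Schwarz and Young,
$$\Big(\sum_ky_k\Big)^q\le C\Big(\sum_k2^{k(q-2)}y_k^2\Big)^{q/2}\big(2^{lq}\big)^{1-q/2}\le C\sum_k\big(2^{k(q-2)}y_k^2+2^{kq}\one_{Y_k}\big).$$
The integral of the last expression is at most $C\sum_k2^{kq}\nu(2^k)$. So $\Phi_q(\nabla\tilde f)$ is bounded by the right-hand side of \eqref{recursion}, for a suitable $C_0$.

Let $\tilde f=\tilde v+\tilde w$ be a decomposition at level $1$, and $Z=\{\tilde v\ne f\}$. Since $\tilde f=f$ outside $\bigcup_k\Omega_{2^k}$,
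$$\mu(Z)\le\|\nabla\tilde v\|_2^2+\sum_k\nu(2^k).$$
The function $\psi=\tilde v-v_1$ equals $w_1$ outside $Z$. Hence \eqref{sign} gives
$$\|\nabla v_1\|_2^2\le\langle\nabla v_1,\nabla\tilde v\rangle+2\mu(Z)^{1/2}\big(\|\nabla v_1\|_2+\|\nabla\tilde v\|_2\big).$$
It follows that $\nu(1)\le C\|\nabla\tilde v\|_2^2+C\sum_k\nu(2^k)$. Proposition \ref{endpoint} bounds $\|\nabla\tilde v\|_2^2$ by $C\Phi_q(\nabla\tilde f)$, and $1\le m^{-q}2^{kq}$ for $k>m$. This proves \eqref{recursion}.

Now fix $m$ with $C_0m^{1-q}\le1/4$, and then $q_1\in(1,q)$ with $4^{m(q-q_1)}\le2$. Write $\Phi(\lambda)=\Phi_{q_1}(\nabla f/\lambda)$, and note that $\Phi(2^k\lambda)\le2^{-kq_1}\Phi(\lambda)$ for $k\ge0$. For $\lambda_0>0$, the number $B=\sup_{\lambda\ge\lambda_0}\nu(\lambda)/\Phi(\lambda)$ is finite, because $\lambda^2\nu(\lambda)\le\|\nabla f\|_2^2$ while $\lambda^2\Phi(\lambda)$ is positive and non-decreasing. By \eqref{recursion},
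$$B\le C_04^m+C_0m^{1-q}4^{m(q-q_1)}B\le C_04^m+B/2 .$$
Thus $B\le2C_04^m$ for every $\lambda_0$, as desired.

\subsection{Proof of the second assertion of Theorem \ref{main}}

We keep the same notation and set $p_1=q_1'$. The function $w_\lambda-w_{2\lambda}=v_{2\lambda}-v_\lambda$ vanishes outside $\Omega_\lambda\cup\Omega_{2\lambda}$, and its image under $A$ is bounded by $3\lambda$. By \eqref{L1} and Proposition \ref{improve},
$$\|A(w_\lambda-w_{2\lambda})\|_1\le C\lambda\Phi(\lambda).$$
By \eqref{L1} and \eqref{energy}, $\|Aw_\Lambda\|_1\le2\|Af\|_2^2/\Lambda$, which tends to $0$ as $\Lambda\to\infty$. Summing over the levels $2^k\lambda$ and using $q_1>1$, we get $\|Aw_\lambda\|_1\le C\lambda\Phi(\lambda)$. Since $|Af|\le\lambda+|Aw_\lambda|$, this proves
\begin{equation}\label{distribution}
\mu\{|R^*F|>2\lambda\}\le C\,\Phi_{q_1}(\Pi F/\lambda)
\end{equation}
when $F=\nabla f$ with $f\in\W$.

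For a general $F\in L^2$, take $f_n\in C_0^\infty(M)$ with $\nabla f_n\to\Pi F$ in $L^2$. Then $R^*\nabla f_n\to R^*F$ in $L^2$, and $\Phi_{q_1}$ is continuous on $L^2$. So \eqref{distribution} holds for $F$.

Multiplying \eqref{distribution} by $\lambda^{q-1}$ and integrating gives \eqref{reverse} for $q_1<q<2$. For $q\ge2$, it follows from $R^*=R^*\Pi$ and Theorem \ref{small}. Finally, \eqref{reverse} with $F=\nabla f$ is the left-hand side of \eqref{comparison}. The right-hand side holds for $1<p<p_0$, by assertion 1 and Theorem \ref{small}.

\section{Localization}

\noindent{\bf Proof of Theorem \ref{local}:} Let $\Delta_0$ be the Laplacian of the hyperbolic plane $\mathbb H^2$. Its spectral gap and bounded geometry give
$$\|e^{-t\Delta_0}\|_{p_0\to p_0}+\sqrt t\,\|\nabla e^{-t\Delta_0}\|_{p_0\to p_0}\le Ce^{-ct},\qquad t>0.$$
On $M$, the hypothesis and the semigroup law give $\|\nabla e^{-t\Delta}\|_{p_0\to p_0}\le C(1+t^{-1/2})$. Hence $M\times\mathbb H^2$ satisfies $(G_{p_0})$. By Theorem \ref{main}, \eqref{comparison} holds on the product for $q_1<p<p_0$.

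Apply it to $f\otimes\varphi$, where $\varphi\in C_0^\infty(\mathbb H^2)$ is fixed and non-zero. The norm $\|\nabla(f\otimes\varphi)\|_p$ is equivalent to $\|\nabla f\|_p+\|f\|_p$. From $\sqrt x=c\int_0^\infty(1-e^{-tx})t^{-3/2}dt$ we obtain
$$\big\|(\Delta+\Delta_0)^{1/2}(f\otimes\varphi)-(\Delta^{1/2}f)\otimes\varphi\big\|_p\le c\|f\|_p\int_0^\infty\|\varphi-e^{-t\Delta_0}\varphi\|_p\frac{dt}{t^{3/2}}\le C\|f\|_p .$$
The theorem follows.

\section{The Hodge projector and the endpoint}\label{hodge}

\noindent{\bf End of the proofs of Theorems \ref{main} and \ref{nsc}:} Let $p>2$. By Theorem \ref{small}, $R^*$ is bounded on $L^p$. So $(R_p)$ implies $(\Pi_p)$, and we have recalled that it implies $(G_p)$.

Conversely, assume $(G_{p_0})$ and $(\Pi_p)$, with $p_0\le p<p_1$. We argue as in \cite{AC}, Lemma 0.1. As $\Pi$ is self-adjoint, it is bounded on $L^{p'}$. Since $p'>q_1$, \eqref{reverse} gives $\|R^*F\|_{p'}\le C\|F\|_{p'}$ for $F\in L^2\cap L^{p'}$. By duality, $(R_p)$ holds. This proves assertion 3 of Theorem \ref{main}, and the case $p=p_0$ completes the proof of Theorem \ref{nsc}.

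\bigskip

\noindent{\bf Proof of Proposition \ref{example}:} The failure of $(R_n)$ is proved in \cite{CCH}. The manifold satisfies $(D)$, the Gaussian upper bound and local Poincar\'e inequalities. Under these conditions, Theorem 1.6 of \cite{CJKS} states that $(G_n)$ is equivalent to
$$\Big(\frac1{\mu(B)}\int_B|\nabla u|^n\Big)^{1/n}\le\frac{C}{r\,\mu(2B)}\int_{2B}|u|$$
for all balls $B$ of radius $r$ and all $u$ harmonic in $2B$. Normalize the mean of $|u|$ on $2B$ to be $1$. Since $\mu(B)\simeq r^n$, we must show that $\int_B|\nabla u|^n\le C$.

The mean value inequality gives $|u|\le C$ on $\frac32B$. Let $o$ be a point of the neck and $d=1+{\rm dist}(\cdot,o)$. Interior estimates give $|\nabla u|\le C(r^{-1}+d^{-1})$ on $B$. This suffices if $r$ is bounded, and in any case on $B\setminus B(o,r/10)$.

If $r$ is large and $B$ meets $B(o,r/10)$, then $u$ is harmonic and bounded on $B(o,r/3)$. Green's representation formula in the corresponding annulus of each end gives $|\nabla u|\le C(r^{-1}+d^{1-n})$ on $B(o,r/10)$. As $d^{1-n}\in L^n$, the proof is complete.

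\section{Final remarks}

Theorem \ref{main} shows when the gradient estimate is an open condition. If $(G_{p_0})$ holds, then it holds for some larger exponent exactly when the Hodge projector is bounded for some exponent larger than $p_0$.

Theorem \ref{nsc} involves an operator on vector fields. We do not know whether its two conditions can be replaced by the single maximal form of $(G_p)$,
$$\Big\|\sup_{t>0}\sqrt t\,|e^{-t\Delta}{\rm div}\,F|\Big\|_{p'}\le C\|F\|_{p'} .$$
Nor does our argument give the optimal value of $p_1$, or the optimal growth of $\|R\|_{p\to p}$ as $p$ increases to $p_0$.

\end{document}
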